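\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\sZ}{s_{\mathbb Z}}
\newcommand{\sQ}{s_{\mathbb Q}}
\newcommand{\g}{\mathfrak g}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\mm}{\mathbf m}
\newcommand{\rr}{\mathbf r}
\newcommand{\CP}{\mathbb{CP}{}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\codim}{\operatorname{codim}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

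\begin{document}

\title{Generic highly twisted definite surgery diagrams are minimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that after sufficiently many twists along a generic null-homologous unlink, any negative-definite surgery diagram with $s$ components describes a $3$-manifold that cannot be obtained by fewer than $s$ Dehn surgeries. This follows from a lower bound for $b_2^+$ of a closed smooth $4$-manifold in terms of the $SU(2)$-representation variety of a submanifold.
\end{abstract}

\keywords{Surgery numbers, indefinite fillings, instantons, Milnor invariants}

\maketitle

\section{Introduction}

Let $Y$ be a closed, connected, oriented $3$-manifold. Its \emph{Dehn surgery number} $\sQ(Y)$ is the least $s$ such that $Y$ is Dehn surgery on an $s$-component link in $S^3$. Allowing only integer coefficients gives $\sZ(Y)\ge\sQ(Y)$. These invariants go back to Auckly~\cite{Auckly}. Every surgery diagram bounds them from above, and the basic problem is to recognise when a diagram is minimal.

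The difficulty lies in indefinite fillings. Golla and Kegel~\cite{GK} found lens spaces with $\sZ=3$, and explained why their linking-form obstruction to indefinite fillings stops at rank two. Daemi, Liu, and Miller Eismeier~\cite{DLME} used Fr{\o}yshov's instanton invariant $q_3$~\cite{Froyshov} to give the first homology spheres with arbitrarily large surgery number. Their examples rest on a formula for connected sums with the Poincar\'e sphere. Here we give a criterion for minimality that starts from an arbitrary link and is read off from classical linking invariants.

Let $K=K_1\cup\dots\cup K_s$ be an oriented link. A \emph{twisting system} for $K$ is an unlink $U=U_1\cup\dots\cup U_n$ in its complement with $\operatorname{lk}(K_i,U_j)=0$ for all $i,j$. For $\mm\in\Z^n$, let $K_\mm$ be obtained from $K$ by $m_j$ right-handed full twists along each $U_j$. For surgery coefficients $\rr\in\Q^s$, the linking matrix $\Lambda_\rr$ of $K_\mm$ does not depend on $\mm$.

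Milnor's triple linking numbers $\bar\mu(K_i,U_j,U_l)$ define alternating bilinear forms $\mu_1,\dots,\mu_s$ on $\R^n$. We call $U$ \emph{generic} if the set
\begin{equation}\label{eq:cone}
\big\{(u_1,u_2,u_3)\in(\R^n)^3 : \mu_i(u_a,u_b)=0\text{ for all }i,a,b\big\}
\end{equation}
has codimension at least $3s-2$. When $n\ge2s$, this holds for all triple linking numbers outside a proper algebraic subset (Lemma~\ref{lem:generic}). Every link admits twisting systems with any prescribed triple linking numbers, by band sums with Borromean rings.

\begin{theorem}\label{thm:main}
Let $U$ be a generic twisting system for an $s$-component link $K$, and let $R\in\Z$. There is an $m_0$ such that the following hold for $Y=S^3_\rr(K_\mm)$ whenever all $m_j\ge m_0$ and all $r_i\ge-R$.
\begin{itemize}
\item[(a)] The minimum of $b_2^-(W)$, over all smooth fillings $W$ of $Y$ with $H_1(W;\Z/2)=0$, is the number of negative eigenvalues of $\Lambda_\rr$.
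\item[(b)] If $\Lambda_\rr$ is negative semidefinite, then
\[
\sQ(Y)=s,
\]
and $\sQ(Y')\ge s$ for every $Y'$ that is homology cobordant to $Y$.
\end{itemize}
\end{theorem}

Mirroring gives the same result for positive-definite diagrams and left-handed twists. There is also a linear bound in which the link is left unchanged. Recall that the triple linking numbers of an algebraically split $n$-component link form an alternating trilinear form on $\R^n$.

\begin{theorem}\label{thm:split}
For each $n\ge4$ there is a proper algebraic subset of the space of alternating trilinear forms with the following property. If $L$ is an algebraically split $n$-component link whose triple linking form lies outside this subset, then for all large $m$
\[
\sQ\big(S^3_{1/m,\dots,1/m}(L)\big)+\sQ\big(S^3_{-1/m,\dots,-1/m}(L)\big)\ge\frac{2n-4}3.
\]
\end{theorem}

\subsection*{Lower bounds from representation varieties}

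Both theorems come from one inequality. Let $N$ be a compact, connected, oriented, smooth $4$-manifold. Let $c_1,\dots,c_n\subset\partial N$ be a framed oriented link, with each component joined to a base point by an arc. Let $N_\mm$ be obtained by attaching a $2$-handle along each $c_j$, with framing $m_j$ relative to the given one. Put
\[
\cR=\big\{(\rho(c_1),\dots,\rho(c_n)) : \rho\in\operatorname{Hom}(\pi_1(N),SU(2))\big\}\subset SU(2)^n,
\]
and let $\cC\subset\mathfrak{su}(2)^n$ be the tangent cone of $\cR$ at the identity. It satisfies $\dim\cC\le\dim\cR$.

\begin{theorem}\label{thm:inequality}
There is an $m_0$, depending only on $N$ and the framed link, with the following property. Suppose that all $m_j\ge m_0$ and that $N_\mm$ embeds smoothly, preserving orientation, in a closed oriented $4$-manifold $X$ with $H_1(X;\Z/2)=0$. Then
\[
b_2^+(X)\ge n-\tfrac13\dim\cC .
\]
\end{theorem}

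The analogue for $U(1)$ is elementary: each homological relation among the $c_j$ gives a class of positive square in $N_\mm$. The theorem says that commutator relations contribute to $b_2^+(X)$ too, even when $N_\mm$ is simply connected and negative definite.

To prove it, we stretch each handle into a long tube and add to the anti-self-duality equation a source term supported in the tubes. The positive twisting lets us prescribe the holonomy around each $c_j$ with an amount of energy that tends to zero as the twisting grows. Solutions are then almost flat on $N$, so they exist only when the prescribed holonomies are close to $\cR$. A mod $2$ count shows that their existence is a condition of codimension at most $3b_2^+(X)$.

\begin{remark}
The count uses the class $w_3$ of the obstruction bundle at the trivial connection. This obstruction bundle appears in Donaldson's work~\cite{Donaldson}, and its class $w_3$ underlies~\cite{Froyshov,DLME}. Our source term is in the spirit of Floer's holonomy perturbations~\cite{Floer}, and the use of small energy to exclude bubbling is familiar from Fintushel and Stern~\cite{FS}. We need neither Floer homology nor gluing.
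\end{remark}

\subsection*{Homology cobordism and concordance}

Gorsky, Lidman, Liu, and Moore~\cite{GLLM} showed that a non-zero triple linking number forces certain surgeries to have infinite order in the homology cobordism group. Theorem~\ref{thm:inequality} detects commutators of every depth.

\begin{theorem}\label{thm:knots}
Let $U$ be a twisting system for a knot $K$, and suppose that $K$ is not null-homotopic in $S^3\setminus U$. If all $m_j$ are large, then $S^3_{-1}(K_\mm)$ has infinite order in the homology cobordism group. In particular, $K_\mm$ is not smoothly slice.
\end{theorem}

\subsection*{Embedding surgeries in 4-manifolds}

Golla and Kegel also obstructed embeddings in $\#^2(\CP\#\CPb)$. For our manifolds we can determine the exact number of summands needed.

\begin{theorem}\label{thm:embedding}
Let $K$ be an algebraically split $s$-component link with a generic twisting system. If all $m_j$ are large, then $S^3_{-1,\dots,-1}(K_\mm)$ embeds smoothly in $\#^k(\CP\#\CPb)$ if and only if $k\ge s$.
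\end{theorem}

\section{Twisted handles, instantons, and representation varieties}

This section contains the proof of Theorem~\ref{thm:inequality}. We write $N_m$ for $N_{(m,\dots,m)}$, and we take $X$ to be connected.

\subsection{Families of holonomies}

We identify $SU(2)$ with the unit quaternions and its Lie algebra $\g$ with the imaginary quaternions. The group $SO(3)$ acts on both by conjugation. Paths are composed from right to left.

The set $\cR$ is compact, semialgebraic, and $SO(3)$-invariant. Its tangent cone $\cC$ consists of the limits of sequences $v_i\in\g^n$ with $\exp(t_iv_i)\in\cR$ for some $t_i\searrow0$. Equivalently, it is the slice $t=0$ of the closure of
\[
\{(t,v)\in\R\times\mathbb H^n : t>0,\ 1+tv\in\cR\}.
\]
Hence $\cC$ is closed and semialgebraic, and $\dim\cC\le\dim\cR$ by~\cite[Section~2.8]{BCR}.

Let $E\to Q$ be an oriented Euclidean vector bundle of rank $3$. For an $SO(3)$-space $Z$, we write $Z_Q$ for the associated bundle with fibre $Z$, so that $\g_Q=E$. By invariance, the distance from $\exp(v)$ to $\cR$ is well defined for $v\in E^{\oplus n}$. Most of our work goes into the following statement.

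\begin{proposition}\label{prop:family}
For each $k\ge0$ there is a finite set $\cQ_k$ of pairs $(Q,E)$ as above, with $Q$ a closed $3k$-manifold, that has the following property. Given $N$, the framed link, and $\delta>0$, let $m$ be sufficiently large. Suppose that $N_m\subset X$, where $X$ is closed, $H_1(X;\Z/2)=0$, and $b_2^+(X)=k$. Then, for some $(Q,E)\in\cQ_k$, every smooth section $\sigma$ of $E^{\oplus n}$ with $|\sigma|\le1$ has a value $\sigma(q)$ whose exponential is within $\delta$ of $\cR$.
\end{proposition}

The threshold for $m$ does not depend on $X$.

\subsection{A model for a twisted handle}

Let $D\subset\mathbb C$ be the unit disc and let $D'$ be the disc of radius $\frac12$. Let $T=\R\times(\R/2\pi\Z)\times D$, with coordinates $(t,\theta,z)$ and the product orientation. Fix a metric on $T$ that is invariant under
\[
S(t,\theta,z)=(t+1,\theta,e^{i\theta}z).
\]
For $p\in\Z$ and $w\in D$, let $C_{p,w}$ be the circle $\theta\mapsto(p,\theta,e^{ip\theta}w)$. We call $T_p=\{p\le t\le p+1\}$ a \emph{block}.

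We build the $j$-th handle of $N_m$ from $T_0\cup\dots\cup T_{m-1}$ and a \emph{cap} $D^2\times D$. The end $t=0$ is glued to $N$ so that $C_{0,0}=c_j$ and the circles $C_{0,w}$ define the given framing. The cap is glued to the end $t=m$ so that $\partial D^2\times\{w\}=C_{m,w}$. The normal bundle of the core disc then has relative Euler number $+m$, as required.

Fix metrics on $N$ and on the cap that continue the metric of $T$ across the gluing regions, and extend the resulting metric over $X$. Our local estimates take place a fixed distance from $\partial N_m$, so corners play no role. Constants in $O(\cdot)$ depend on these fixed choices, but never on $m$ or $X$. The same goes for the meaning of ``$m$ is large''.

Choose a non-decreasing smooth function $\beta(|z|)$ that equals $-1$ near $z=0$ and is supported in the interior of $D'$. Put
\[
\tau=\frac1{2\pi}\,d\big(\beta\,(d\arg z-t\,d\theta)\big),\qquad \nu=\frac1{2\pi}\,d\beta\wedge d\arg z .
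\]
Then $\tau$ is a smooth, closed, $S$-invariant $2$-form on $T$, and $\nu$ is a probability measure on $D'$. Since $\tau\wedge\tau=-\frac1{4\pi^2}\,dt\wedge d\theta\wedge d(\beta^2)\wedge d\arg z$, we have
\begin{equation}\label{eq:positive}
\int_{T_p}\tau\wedge\tau=+1 .
\end{equation}
This is where the sign of the twisting enters.

Cut the block open along $\theta=0$, and let $\widehat T_p=[p,p+1]\times[0,2\pi]\times D'$. Let $\ell_{p,w}$ be the loop in $\widehat T_p$ that runs straight from $(p,0,w)$ to $(p+1,0,w)$, along $C_{p+1,w}$, straight to $(p,2\pi,w)$, and backwards along $C_{p,w}$. These loops fibre the part of $\partial\widehat T_p$ lying over the boundary of the rectangle. There $\tau$ restricts to the pull-back of $\nu$ under the parameter $w$, and $\tau$ vanishes on the rest of $\partial\widehat T_p$. By Stokes' theorem, every $1$-form $a$ on $\widehat T_p$ satisfies
\begin{equation}\label{eq:stokes}
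\int_{\widehat T_p}\tau\wedge da=\int_{D'}\Big(\oint_{\ell_{p,w}}a\Big)\,\nu(w).
\end{equation}

\subsection{The equations}

We use connections $A$ of class $W^{1,6}\subset C^0$ on the trivial $SU(2)$-bundle over $X$. Let $\cB$ be their quotient by the $W^{2,6}$ gauge transformations that equal $1$ at the base point. This is a Banach manifold with an action of $SO(3)$; compare~\cite[Section~5.1]{DK}.

A connection determines frames $f_p$ at the points $(p,0,0)$ of each handle, as follows. Let $f_0$ be the parallel transport of the standard frame at the base point along the chosen arc. Let $\lambda_{p,w}$ be the polygonal path through
\[
(p,0,0),\quad(p,0,w),\quad(p+1,0,w),\quad(p+1,0,0).
\]
Write the transport of $f_p$ along $\lambda_{p,w}$ as $f'u(w)$, where $u(w)\in SU(2)$ and $u(0)=1$. Then set
\begin{equation}\label{eq:frame}
f_{p+1}=f'\exp\Big(\int_{D'}\im u(w)\,\nu(w)\Big).
\end{equation}
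Finally, spread $f_p$ over $\widehat T_p$ by parallel transport along the images under $S^p$ of the straight segments in $\widehat T_0$ that start at the origin.

We use these frames to identify the adjoint bundle with $\g$, almost everywhere on the support of $\tau$. Let $b$ range over the $nm$ blocks. Define the \emph{flux} $\phi(A)\in\g^{nm}$ by
\[
\phi_b(A)=\int_b\tau\wedge F_A .
\]
For $\xi\in\g^{nm}$, let $\omega(A,\xi)$ be the bounded $2$-form that equals $\tau\otimes\xi_b$ on the block $b$ and vanishes elsewhere. Given $\sigma\in\g^n$, let $\eta(\sigma)\in\g^{nm}$ have the entry $\sigma_j/m$ on each block of the $j$-th handle. We use Euclidean norms, so $|\eta(\sigma)|=m^{-1/2}|\sigma|$. Our equations, in the unknowns $A$ and $\xi$, are
\begin{align}
\big(F_A-\omega(A,\xi)\big)^+&=0,\label{eq:asd}\\
\phi(A)&=\eta(\sigma).\label{eq:flux}
\end{align}

Parallel transport along paths of bounded length is given by a convergent power series in $A\in C^0$. Hence $\phi$ is smooth, and $\omega$ is a smooth map from $C^0\times\g^{nm}$ to $L^\infty$. Since $W^{1,6}\hookrightarrow C^0$ is compact, $\omega$ has compact derivative as a map to $L^6$. Both maps respect based gauge transformations and are $SO(3)$-equivariant.

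\begin{lemma}\label{lem:energy}
If $(A,\xi)$ solves~\eqref{eq:asd}, then
\[
|\xi|^2\le2\langle\xi,\phi(A)\rangle\qquad\text{and}\qquad\|F_A\|_{L^2(X)}=O(|\xi|).
\]
If it also solves~\eqref{eq:flux} with $|\sigma|\le1$, then $|\xi|\le2m^{-1/2}$.
\end{lemma}

\begin{proof}
The bundle is trivial, so $\int_X\langle F_A\wedge F_A\rangle=0$. Therefore
\[
\|F_A\|_{L^2}^2=2\|F_A^+\|_{L^2}^2=2\|\omega^+\|_{L^2}^2=O(|\xi|^2).
\]
Since $F_A-\omega$ is anti-self-dual, \eqref{eq:positive} gives
\[
0\ge\int_X\big\langle(F_A-\omega)\wedge(F_A-\omega)\big\rangle=-2\langle\xi,\phi(A)\rangle+|\xi|^2 .
\]
The last claim follows from the Cauchy--Schwarz inequality.
\end{proof}

We need two standard consequences of Uhlenbeck's gauge-fixing theorem~\cite{Uhlenbeck,Wehrheim}.
\begin{itemize}
\item[(U1)] On a fixed smooth closed ball with a fixed metric, a connection with $\epsilon=\|F_A\|_{L^6}$ small has a trivialisation in which its connection form $a$ satisfies $\|a\|_{W^{1,6}}+\|a\|_{C^0}=O(\epsilon)$.
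\item[(U2)] There is a universal $\epsilon_0>0$ such that each point of a Riemannian $4$-manifold has arbitrarily small ball neighbourhoods $B'\Subset B$, and a constant $C_B$, with
\[
\|F_A\|_{L^6(B')}\le C_B\big(\|F_A\|_{L^2(B)}+\|F_A^+\|_{L^\infty(B)}\big)
\]
whenever the term in brackets is at most $\epsilon_0$.
\end{itemize}
To see (U2), take $B$ so small that its metric is nearly Euclidean. In Uhlenbeck's gauge we have $d^*a=0$ and $d^+a=F_A^+-(a\wedge a)^+$, and $\|a\|_{L^4}$ is small. This smallness absorbs the quadratic term in the interior $W^{1,3}$ estimate. Since $W^{1,3}\subset L^{12}$, a second interior estimate bounds $a$ in $W^{1,6}$.

\begin{lemma}\label{lem:compact}
For large $m$, the solutions of~\eqref{eq:asd} with $|\xi|\le2m^{-1/2}$ form a compact subset of $\cB\times\g^{nm}$.
\end{lemma}

\begin{proof}
For these solutions, $\|F_A\|_{L^2(X)}+\|F_A^+\|_{L^\infty(X)}=O(m^{-1/2})$, which is less than $\epsilon_0$ for large $m$. Covering $X$ by finitely many balls from (U2) bounds $\|F_A\|_{L^6(X)}$. This bound depends on $X$, but the threshold for $m$ does not.

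Take a sequence of solutions $(A_i,\xi_i)$. By Uhlenbeck's weak compactness theorem, after passing to a subsequence and changing gauge, $A_i$ converges weakly in $W^{1,6}$, and hence uniformly, to some $A$. By the local slice theorem~\cite{Wehrheim}, we may also assume that $a_i=A_i-A$ satisfies $d_A^*a_i=0$. We may further assume that $\xi_i$ converges. Then
\[
d_A^+a_i=\omega(A_i,\xi_i)^+-F_A^+-(a_i\wedge a_i)^+
\]
converges in $L^6$, so $a_i$ converges in $W^{1,6}$ by ellipticity. This gives compactness modulo all gauge transformations. Since $SO(3)$ is compact, the lemma follows.
\end{proof}

\subsection{The holonomy of a solution}

\begin{lemma}\label{lem:holonomy}
Let $\delta>0$, and let $m$ be large in terms of $\delta$. If \eqref{eq:asd} and~\eqref{eq:flux} have a solution with $|\sigma|\le1$, then $\exp\sigma$ is within $\delta$ of $\cR$.
\end{lemma}

\begin{proof}
We first show that the holonomy around the based loop $c_j$ is $\exp\sigma_j+O(m^{-1/2})$.

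Work in the $j$-th handle. For $0\le p<m$, let $\epsilon_p$ be the $L^6$ norm of $F_A$ on a smooth ball slightly larger than $\widehat T_p$ in the universal cover of $T$. We choose these balls to be $S$-translates of one another. Define $\epsilon_m$ likewise for the part $D^2\times D'$ of the cap. We have $|F_A^+|=O(|\xi_b|)$ on the block $b$, and $F_A^+=0$ off the blocks. Apply (U2) to a family of balls with bounded overlap and finitely many isometry types. Together with Lemma~\ref{lem:energy}, this gives
\begin{equation}\label{eq:sum}
\sum_{p=0}^m\epsilon_p^2=O(|\xi|^2)=O(1/m).
\end{equation}

Join $C_{p,w}$ to $(p,0,0)$ by a radial segment. Let $h_p(w)$ be the holonomy of this loop in the frame $f_p$, and consider the average
\[
H_p=\int_{D'}h_p(w)\,\nu(w)\in\mathbb H .
\]

Fix $p<m$ and write $\epsilon=\epsilon_p$. Take the trivialisation (U1) over $\widehat T_p$, normalised to agree with $f_p$ at $(p,0,0)$, and let $a$ be the connection form. Transport along a path of bounded length in $\widehat T_p$ is then $1-\int a+O(\epsilon^2)$. In particular, the frame used to define the flux $\phi_p$ of this block is $1+O(\epsilon)$. Using~\eqref{eq:stokes}, we get
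\begin{equation}\label{eq:phi}
\phi_p=\int_{D'}\Big(\oint_{\ell_{p,w}}a\Big)\nu(w)+O(\epsilon^2),\qquad\text{so}\quad\phi_p=O(\epsilon).
\end{equation}

Let $v(w)$ be the transport along $\lambda_{p,w}$, written in the frames $f_p$ and $f_{p+1}$. In~\eqref{eq:frame} we have $u(w)=1+O(\epsilon)$, and therefore
\[
v(w)=1+y(w)+O(\epsilon^2),\qquad y(w)=O(\epsilon),\qquad\int_{D'}y\,\nu=0 .
\]
Computing the holonomy of $\ell_{p,w}$ in two ways gives
\begin{equation}\label{eq:square}
h_p(w)^{-1}\,v(w)^{-1}\,h_{p+1}(w)\,v(w)=1-\oint_{\ell_{p,w}}a+O(\epsilon^2).
\end{equation}
The element $h_p(0)^{-1}h_p(w)$ is the holonomy of a loop that closes up in $\widehat T_p$. Thus $h_p(w)=H_p+O(\epsilon)$, and by~\eqref{eq:square} also $h_{p+1}(w)=H_p+O(\epsilon)$. We can now rewrite~\eqref{eq:square} as
\[
h_{p+1}(w)+[H_p,y(w)]=h_p(w)-H_p\oint_{\ell_{p,w}}a+O(\epsilon^2).
\]
The commutator disappears when we average over $w$. By~\eqref{eq:phi},
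\[
H_{p+1}=H_p\exp(-\phi_p)+O(\epsilon_p^2).
\]

Each $\phi_p$ equals $\sigma_j/m$, and multiplication by a unit quaternion is an isometry. So~\eqref{eq:sum} gives $H_m=H_0\exp(-\sigma_j)+O(1/m)$. The circles $C_{m,w}$ bound discs in the cap, so $H_m=1+O(\epsilon_m)$. Since $H_0=h_0(0)+O(\epsilon_0)$, we conclude that $h_0(0)=\exp\sigma_j+O(m^{-1/2})$, as claimed.

Now fix a finite presentation of $\pi_1(N)$ whose generators include the $c_j$. Choose smooth loops for the generators, and null-homotopies for the relators, in $\operatorname{int}N\cup c_1\cup\dots\cup c_n$. Subdivide each null-homotopy into finitely many pieces lying in small balls, and apply (U2) and (U1) there. This shows that the holonomies of the generators satisfy each relation up to an error $O(m^{-1/2})$. By compactness of $SU(2)$, they approach the set of exact solutions of the relations, uniformly as $m\to\infty$. The lemma follows.
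\end{proof}

\subsection{Counting solutions}

Consider a smooth Fredholm section of a Banach vector bundle, of index zero and with compact zero set. It has an \emph{Euler number} in $\Z/2$, which counts the zeros of a small transverse perturbation. See~\cite{Brussee,Siebert}; orientations are not needed modulo $2$. We use three properties.
\begin{itemize}
\item The Euler number is invariant under homotopies and cobordisms with compact zero set.
\item If one component of the section is transverse to zero, we may restrict the other component to its zero set.
\item If the zero set is a manifold whose tangent spaces are the kernels of the linearisation, the Euler number is the top Stiefel--Whitney number of the cokernel bundle.
\end{itemize}

Suppose that $H_1(X;\Z/2)=0$ and $b_2^+(X)=k$. Then $b_1(X)=0$, and $A\mapsto F_A^+$ is an $SO(3)$-equivariant Fredholm section over $\cB$ of index $-3k$. Its zero set is the compact set of flat connections. For a pair $(Q,E)$ with $Q$ closed of dimension $3k$, it induces a section of index zero over $\cB_Q$. Let $e_X(Q,E)$ be its Euler number.

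This number depends only on the class of $(Q,E)$ in the unoriented bordism group $\mathfrak N_{3k}(BSO(3))$, which is finite. We let $\cQ_k$ contain one representative of each class.

\begin{lemma}\label{lem:count}
There is a pair $(Q,E)\in\cQ_k$ with $e_X(Q,E)=1$.
\end{lemma}

\begin{proof}
Choose loops $\gamma_1,\dots,\gamma_l$ generating $\pi_1(X)$, and put $d=k+l$. Let $P=\R P^{2d}\times\R P^d$. Let $L_1,L_2$ be the tautological line bundles of the factors, with first Stiefel--Whitney classes $x,y$. For $E=L_1\oplus L_2\oplus(L_1\otimes L_2)$ we have
\[
w_3(E)^d[P]=x^dy^d(x+y)^d[P]=1 .
\]

Let $\psi\colon\cB\to\g^l$ record the imaginary parts of the holonomies around the $\gamma_i$. The section $(F^+,\psi)$ over $\cB_P$ has index zero. At a zero, the connection is flat with holonomy in $\{\pm1\}$, so it is trivial because $H_1(X;\Z/2)=0$. The zero set is therefore a copy of $P$.

At the trivial connection, the linearisation of $F^+$ on $\cB$ has kernel $H^1(X;\R)\otimes\g=0$ and cokernel $H^+(X)\otimes\g$. So the zero set of $(F^+,\psi)$ is cut out cleanly, with cokernel bundle $E^{\oplus d}$, and the Euler number is $1$.

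Now deform $\psi$ linearly to the pull-back of a transverse section of $E^{\oplus l}\to P$, with zero set $Q$. All zeros remain among the flat connections, so the Euler number does not change. At the end of the deformation it equals $e_X(Q,E|_Q)$. Replace $(Q,E|_Q)$ by its representative in $\cQ_k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:family}]
Take $m$ as in Lemmas~\ref{lem:compact} and~\ref{lem:holonomy}, and $(Q,E)$ as in Lemma~\ref{lem:count}. Let $\sigma$ be a section of $E^{\oplus n}$ with $|\sigma|\le1$. Over $(\cB\times\g^{nm})_Q$, consider two homotopies of Fredholm sections of index zero, with parameter $t\in[0,1]$:
\[
\big((F_A-\omega)^+,\ (1-t)\xi+t\phi(A)\big)\qquad\text{and}\qquad\big((F_A-\omega)^+,\ \phi(A)-\eta(t\sigma)\big).
\]
The first ends where the second begins. At a zero of the first, Lemma~\ref{lem:energy} gives
\[
0=\langle\xi,(1-t)\xi+t\phi(A)\rangle\ge\tfrac12|\xi|^2,
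\]
so $\xi=0$. At a zero of the second, the same lemma gives $|\xi|\le2m^{-1/2}$. Both zero sets are therefore compact, by Lemma~\ref{lem:compact}.

The initial section has second component $\xi$, so its Euler number is $e_X(Q,E)=1$. Hence the final section has a zero. That is, \eqref{eq:asd} and~\eqref{eq:flux} can be solved for $\sigma(q)$ at some $q\in Q$. Lemma~\ref{lem:holonomy} completes the proof.
\end{proof}

\subsection{The obstruction to embeddings}

\begin{proof}[Proof of Theorem~\ref{thm:inequality}]
Consider the finitely many pairs $(Q,E)\in\cQ_k$ with $3k<\codim\cC$. For each of them, general position gives a smooth section $\sigma$ of $E^{\oplus n}$ that misses $\cC_Q$. Since $Q$ is compact, the definition of $\cC$ shows that $\exp(t\sigma)$ misses $\cR_Q$ for all small $t>0$. After rescaling, we may thus assume that $|\sigma|\le1$ and that $\exp\sigma$ has distance greater than $\delta$ from $\cR$ everywhere, with one $\delta>0$ for all these pairs. By Proposition~\ref{prop:family}, there is an $m_0$ such that $N_{m_0}$ embeds in no closed $X$ with $H_1(X;\Z/2)=0$ and $3b_2^+(X)<\codim\cC$.

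Suppose that $N_\mm\subset X$ with all $m_j\ge m_0$. Blowing up a point on the core of a handle lowers its framing by one. So $N_{m_0}$ embeds in a connected sum of $X$ with copies of $\CPb$, which has the same $b_2^+$ and $H_1$ as $X$. Hence $3b_2^+(X)\ge\codim\cC=3n-\dim\cC$.
\end{proof}

\section{Applications}

We begin with two elementary lemmas. For a symmetric matrix $\Lambda$, we write $n_+(\Lambda)$, $n_-(\Lambda)$, and $n_0(\Lambda)$ for its numbers of positive, negative, and zero eigenvalues. The first lemma is also used in~\cite{DLME}.

\begin{lemma}\label{lem:rational}
Let $Y$ be surgery on a link with rational coefficients $r_i$ and linking matrix $\Lambda$. Then $Y$ bounds simply connected $4$-manifolds $V^+$ and $V^-$ with $b_2^\pm(V^\pm)=n_\pm(\Lambda)$. Moreover, $V^+$ contains the trace of the link with framings $\lfloor r_i\rfloor$.
\end{lemma}

\begin{proof}
Expand $r_i=a_0-1/(a_1-1/(a_2-\cdots))$, with $a_0=\lfloor r_i\rfloor$ and all other entries at most $-2$. Reverse slam dunks give an integral diagram~\cite[Section~5.3]{GS}, and we let $V^+$ be its trace. Eliminating each chain from its far end shows that the intersection form is rationally the sum of $\Lambda$ and a negative-definite form. The construction of $V^-$ is the mirror image of this one.
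\end{proof}

\begin{lemma}\label{lem:generic}
The following hold outside a proper algebraic subset of the space of forms.
\begin{itemize}
\item[(a)] If $n\ge2s$, the set~\eqref{eq:cone} has codimension at least $3s-2$.
\item[(b)] If $n\ge4$ and $\mu$ is an alternating trilinear form on $\R^n$, the set of triples with $\mu(u_a,u_b,\cdot)=0$ for all $a,b$ has codimension at least $2n-4$.
\end{itemize}
\end{lemma}

\begin{proof}
The triples spanning a subspace of dimension $0,1,2,3$ have codimension $3n$, $2n-2$, $n-2$, $0$, respectively. Such a triple imposes $0,0,s,3s$ independent linear conditions on the forms in (a), and $0,0,n-2,3n-8$ on the form in (b). So the set of pairs consisting of a triple and forms that satisfy the conditions has codimension at least $3s-2$ in (a), and at least $2n-4$ in (b). The forms over which the fibre has smaller codimension make up a semialgebraic set of positive codimension. Such a set lies in a proper algebraic subset~\cite[Section~2.8]{BCR}.
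\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N$ be the handlebody with a dotted circle for each $U_j$ and a $(-R)$-framed $2$-handle along each $K_i$. Let $c_j$ be a $0$-framed meridian of $U_j$. The handles along the $c_j$ cancel the $1$-handles, and this identifies $N_\mm$ with the trace of $K_\mm$ with all framings $-R$; see~\cite[Section~5.4]{GS}.

We have $\pi_1(N)=\langle x_1,\dots,x_n\mid w_1,\dots,w_s\rangle$, where $x_j$ is the class of $c_j$ and $w_i$ is the class of $K_i$. Modulo threefold commutators, $w_i$ is the product over $j<l$ of the $[x_j,x_l]$, with exponents the triple linking numbers $\mu_i^{jl}$~\cite{Milnor}. Hence
\[
w_i(\exp tv)=1+t^2\sum_{j<l}\mu_i^{jl}[v_j,v_l]+O(t^3),
\]
uniformly for bounded $v\in\g^n$, and the sum vanishes for $v\in\cC$. Regard $v$ as a triple $(u_1,u_2,u_3)$ of vectors in $\R^n$. The three components of the sum are $2\mu_i(u_2,u_3)$, $2\mu_i(u_3,u_1)$, and $2\mu_i(u_1,u_2)$. So $\cC$ lies in the set~\eqref{eq:cone}, and $\codim\cC\ge3s-2$. We take $m_0$ from Theorem~\ref{thm:inequality}.

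Let $W$ be a filling of $Y$ with $H_1(W;\Z/2)=0$. Put $X=V^+\cup-W$, with $V^+$ as in Lemma~\ref{lem:rational}. Then $H_1(X;\Z/2)=0$. Since $\lfloor r_i\rfloor\ge-R$, a blow-up of $X$ contains $N_\mm$. Theorem~\ref{thm:inequality} gives $3b_2^+(X)\ge3s-2$, so $b_2^+(X)\ge s$.

On the other hand, the image of $H_2(V^+;\Q)\oplus H_2(W;\Q)$ in $H_2(X;\Q)$ has codimension at most $b_1(Y)=n_0(\Lambda_\rr)$. Therefore
\[
s\le b_2^+(X)\le n_+(\Lambda_\rr)+b_2^-(W)+n_0(\Lambda_\rr),
\]
which says that $b_2^-(W)\ge n_-(\Lambda_\rr)$. The filling $V^-$ attains this bound. This proves (a).

For (b), suppose that $Y'$ is homology cobordant to $Y$ and has a surgery diagram with $s'$ components and linking matrix $\Lambda'$. Attaching the cobordism to the filling $V^-$ of $Y'$ gives a filling of $Y$ with $H_1=0$ and $b_2^-=n_-(\Lambda')$. Since $b_1(Y')=b_1(Y)$, part (a) gives
\[
s'\ge n_-(\Lambda')+n_0(\Lambda')\ge n_-(\Lambda_\rr)+n_0(\Lambda_\rr)=s .
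\]
The given diagram shows that $\sQ(Y)\le s$.
\end{proof}

\begin{example}
Let $n=4s$, and suppose that $w_i=[x_{4i-3},x_{4i-2}][x_{4i-1},x_{4i}]$. The set~\eqref{eq:cone} is then a product of $s$ copies of $\{a\times b+c\times d=0\}\subset(\R^3)^4$. The defining map is a submersion unless all four vectors lie on one line, which happens on a set of dimension $6$. So each factor has codimension $3$, and $U$ is generic. Theorem~\ref{thm:main} applies to every link in these homotopy classes, however it is knotted and linked.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Let $M$ be $0$-surgery on $L$, and let $Y_\pm$ be $(\pm1/m)$-surgery. Take $N=M\times[0,1]$, with the $2n$ framed curves given by the $0$-framed meridians of $L$ in both boundary components. Slam dunks show that $\partial N_m=Y_-\sqcup-Y_+$. We have $H_1(N_m)=0$ and $b_2(N_m)=2n$. The intersection form is unimodular and vanishes on the rank $n$ subgroup $H_2(M)$, so $b_2^+(N_m)=n$.

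The set $\cR$ lies in the diagonal of $SU(2)^n\times SU(2)^n$. Suppose that a representation of $\pi_1(M)$ sends the meridians to $\exp(tv_j)$, with $v$ bounded. Each Wirtinger generator is conjugate to a meridian, so it maps to $1+O(t)$. Fixed products of threefold commutators therefore map to $1+O(t^3)$. It follows that the $i$-th longitude maps to
\[
1+t^2\sum_{j<l}\mu_{ijl}[v_j,v_l]+O(t^3),
\]
where $\mu$ is the triple linking form. The longitudes are trivial in $\pi_1(M)$, so $\cC$ lies in a diagonal copy of the set in Lemma~\ref{lem:generic}(b). For $\mu$ as in that lemma, $\cC$ has codimension at least $3n+(2n-4)$ in $\g^{2n}$.

By Lemma~\ref{lem:rational}, there are simply connected fillings $W_\pm$ of $Y_\pm$ with $b_2^\pm(W_\pm)\le\sQ(Y_\pm)$. For large $m$, Theorem~\ref{thm:inequality} applied to $W_+\cup N_m\cup-W_-$ gives
\[
\sQ(Y_+)+n+\sQ(Y_-)\ge n+\frac{2n-4}3 .\qedhere
\]
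\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:knots}]
Define $N$ as in the proof of Theorem~\ref{thm:main}, with $s=1$ and $R=1$. The word $w_1$ is non-trivial and $SU(2)$ contains a free group of rank $n$. So $\cR$ is a proper real-analytic subset of the connected manifold $SU(2)^n$, and $\dim\cC<3n$.

Let all $m_j$ be large. The trace $N_\mm$ is negative definite, with boundary $Y=S^3_{-1}(K_\mm)$. By Theorem~\ref{thm:inequality}, $Y$ has no filling with $H_1=0$ and $b_2^-=0$. If $Y$ had finite order $p$, it would be homology cobordant to $\#^{p-1}(-Y)$. The boundary sum of $p-1$ copies of $-N_\mm$ would then give such a filling. The last claim holds because $(-1)$-surgery on a slice knot bounds a homology ball.
\end{proof}

\section{Smooth embeddings in \texorpdfstring{$\#^k(\CP\#\CPb)$}{connected sums of projective planes}}

\begin{proof}[Proof of Theorem~\ref{thm:embedding}]
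Let $Y=S^3_{-1,\dots,-1}(K_\mm)$, which is a homology sphere. The double of the surgery trace is $\#^s(\CP\#\CPb)$ by~\cite[Section~5.1]{GS}. So $Y$ embeds when $k\ge s$.

Conversely, suppose that $Y$ embeds smoothly in a closed oriented $X$ with $H_1(X;\Z/2)=0$. Then $Y$ separates, and $X=W\cup-W'$ for two fillings $W,W'$ of $Y$. By Mayer--Vietoris, both have trivial first homology modulo $2$. Theorem~\ref{thm:main}(a) gives
\[
b_2^-(X)\ge b_2^-(W)\ge s\qquad\text{and}\qquad b_2^+(X)\ge b_2^-(W')\ge s .
\]
In particular, $k\ge s$.
\end{proof}

These restrictions are special to the smooth category, since every homology sphere bounds a contractible topological $4$-manifold~\cite{Freedman}.

\section{What twisted handles cannot detect}

The twists must have the same sign. Let $K\cup U$ be the Borromean rings and let $\mm=(m,-m-1)$. Then $K_\mm$ is, up to mirroring, the two-bridge knot with fraction $(2m+1)^2/2m$. This knot is ribbon for every $m\ge1$~\cite{Lisca}, so Theorem~\ref{thm:knots} fails for mixed signs.

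Our method bounds $b_2^+$ or $b_2^-$ of a filling separately. Every lens space bounds simply connected definite manifolds of both signs. So the results of this paper do not answer the question of Golla and Kegel~\cite{GK} on whether $\sZ$ is bounded on lens spaces.

Finally, we have not made $m_0$ explicit. The proof needs long tubes, but we do not know whether the conclusion does.

\begin{question}
Does the inequality of Theorem~\ref{thm:split} hold for every $m\ge1$?
\end{question}

\begin{thebibliography}{GLLM20}

\bibitem[Auc97]{Auckly}
D.~Auckly, \emph{Surgery numbers of $3$-manifolds: a hyperbolic example}, Geometric topology (Athens, GA, 1993), AMS/IP Stud. Adv. Math. 2, Amer. Math. Soc., 1997, 21--34.

\bibitem[BCR98]{BCR}
J.~Bochnak, M.~Coste, and M.-F.~Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[Bru96]{Brussee}
R.~Brussee, \emph{The canonical class and the $C^\infty$ properties of K\"ahler surfaces}, New York J. Math. \textbf{2} (1996), 103--146.

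\bibitem[DLME26]{DLME}
A.~Daemi, X.~Liu, and M.~Miller Eismeier, \emph{Instantons, indefinite $4$-manifolds, and Dehn surgery}, arXiv:2608.27904.

\bibitem[Don86]{Donaldson}
S.~K.~Donaldson, \emph{Connections, cohomology and the intersection forms of $4$-manifolds}, J. Differential Geom. \textbf{24} (1986), 275--341.

\bibitem[DK90]{DK}
S.~K.~Donaldson and P.~B.~Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem[FS85]{FS}
R.~Fintushel and R.~J.~Stern, \emph{Pseudofree orbifolds}, Ann. of Math. (2) \textbf{122} (1985), 335--364.

\bibitem[Flo88]{Floer}
A.~Floer, \emph{An instanton-invariant for $3$-manifolds}, Comm. Math. Phys. \textbf{118} (1988), 215--240.

\bibitem[Fre82]{Freedman}
M.~H.~Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem[Fr{\o}23]{Froyshov}
K.~A.~Fr{\o}yshov, \emph{Mod $2$ instanton homology and $4$-manifolds with boundary}, preprint, 2023.

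\bibitem[GK26]{GK}
M.~Golla and M.~Kegel, \emph{Lens spaces that cannot be obtained by two integral surgeries}, arXiv:2610.16431.

\bibitem[GS99]{GS}
R.~E.~Gompf and A.~I.~Stipsicz, \emph{$4$-manifolds and Kirby calculus}, Grad. Stud. Math. 20, Amer. Math. Soc., 1999.

\bibitem[GLLM20]{GLLM}
E.~Gorsky, T.~Lidman, B.~Liu, and A.~H.~Moore, \emph{Triple linking numbers and Heegaard Floer homology}, arXiv:2006.15484.

\bibitem[Lis07]{Lisca}
P.~Lisca, \emph{Lens spaces, rational balls and the ribbon conjecture}, Geom. Topol. \textbf{11} (2007), 429--472.

\bibitem[Mil57]{Milnor}
J.~Milnor, \emph{Isotopy of links}, Algebraic geometry and topology, Princeton University Press, 1957, 280--306.

\bibitem[Sie96]{Siebert}
B.~Siebert, \emph{Gromov--Witten invariants of general symplectic manifolds}, arXiv:dg-ga/9608005.

\bibitem[Uhl82]{Uhlenbeck}
K.~K.~Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982), 31--42.

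\bibitem[Weh04]{Wehrheim}
K.~Wehrheim, \emph{Uhlenbeck compactness}, European Mathematical Society, 2004.

\end{thebibliography}

\end{document}
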